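\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{exam}[theo]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\fin}{$\quad_{\blacksquare}$\medskip}

\title{Naishul's theorem for symplectic maps in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that two symplectic maps which are conjugated by a symplectic homeomorphism near generic fixed points have linearly conjugate derivatives there. Thus, in every dimension, the rotation numbers of such a point and its hyperbolic multipliers are $C^0$ symplectic invariants.
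\end{abstract}

\section{Introduction}
A differentiable change of coordinates preserves the eigenvalues of a map at a fixed point. A continuous one may destroy them: by the Grobman--Hartman theorem, a hyperbolic point remembers only two dimensions and two signs. Eigenvalues of modulus one behave differently. Like Poincar\'e's rotation number on the circle, they can sometimes be read from the orbits alone. The basic result of this kind is the following.

\begin{theo}[Naishul \cite{Nai}]
Let $f$ and $g$ be germs of holomorphic, or area preserving, diffeomorphisms of the plane whose derivatives at the fixed point are rotations. If an orientation preserving homeomorphism conjugates the germs, then the two rotations have the same angle.
\end{theo}

This theorem is well understood on surfaces. Gambaudo and P\'ecou \cite{GP} traced it to the linking of orbits. P\'erez-Marco \cite{PM} and Gambaudo, Le Calvez and P\'ecou \cite{GLP} obtained it from the prime ends of invariant continua. In a related direction, Gambaudo and Ghys \cite{GG} proved that the mean rotation of the derivative of a disc map is invariant under area preserving conjugacies.

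The extensions to higher dimensions that we know of concern a single angle, measured in a distinguished plane. This is the normal plane to an invariant torus of codimension two in \cite{GP}, the complex fibre over an invariant curve in the work of Ponce \cite{Pon}, and the centre manifold of a semi-indifferent germ of $\C^2$ in the work of Lyubich, Radu and Tanase \cite{LRT}. When several angles are present, orbits do not link and prime ends are not available. Moreover, the literal statement fails for symplectic maps of $\R^4$, even if the conjugacy preserves volume (Example \ref{ex}).

The natural continuous changes of coordinates for symplectic maps are the {\it symplectic homeomorphisms}, that is, the homeomorphisms which are uniform limits of symplectic diffeomorphisms. Beyond dimension two they are very flexible. They can shrink symplectic discs \cite{BO}, and they can violate the Arnold conjecture \cite{BHS1}. On the rigid side, the Floer barcode of a Hamiltonian diffeomorphism is $C^0$ continuous on surfaces and on closed aspherical manifolds \cite{LSV,BHS2,KS}. This is global information about actions and indices, and it gives no direct access to the multipliers of a germ.

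In this work we show that symplectic homeomorphisms preserve the whole derivative at a generic fixed point. All the rotation numbers are invariant, each one separately. So are the eigenvalues off the unit circle, together with their Jordan blocks, although a topological conjugacy does not see them. We assume no Diophantine condition, no linearizability and no modulus of continuity for the conjugacy. Some questions remain open. We do not treat rational rotation numbers, and at a multiple eigenvalue of modulus one we recover only the Krein signature. We also do not know whether the rotation numbers of a generic elliptic point are preserved, up to sign, by arbitrary homeomorphisms.

\section{Symplectic germs and their conjugacies}
Let $V=\R^{2d}$, with points $x=(q,p)$, symplectic form $\omega(x,x')=q\cdot p'-p\cdot q'$ and primitive $\lambda=\frac12\omega(x,dx)$. A {\it symplectic germ} is a $C^\infty$ local diffeomorphism of $V$ which fixes $0$ and preserves $\omega$. Two symplectic germs $f,g$ are {\it conjugated by a symplectic homeomorphism} if $h\circ f=g\circ h$ near $0$, where $h$ is a local homeomorphism fixing $0$ which is, on some ball around $0$, a uniform limit of smooth symplectic embeddings $h_k$. The $h_k$ are not required to conjugate $f$ to $g$. We may assume $h_k(0)=0$. By degree theory, $h_k^{-1}$ is defined on a fixed ball for large $k$ and converges there to $h^{-1}$. Hence the relation is symmetric. For $d=1$, the maps $h$ are the local homeomorphisms preserving area and orientation.

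\begin{exam}\label{ex}
The time one map of the Hamiltonian $(\alpha+p)|z|^2/2$ on $\C\times\R^2$ is
\[
f_\alpha(z,q,p)=\big(e^{-i(\alpha+p)}z,\ q+|z|^2/2,\ p\big).
\]
The volume preserving homeomorphism $(z,q,p)\mapsto(e^{2i(\alpha-\beta)q/|z|^2}z,q,p)$, extended by the identity on $z=0$, conjugates $f_\alpha$ to $f_\beta$ for all $\alpha,\beta$.
\end{exam}

Let $A$ be a linear symplectic map. Its {\it hyperbolic part} is its restriction to the sum of the generalized eigenspaces whose eigenvalues lie off the unit circle. For $0<\theta<1/2$, the {\it Krein signature} $s_A(\theta)\in\Z$ is the signature of the Hermitian form $-i\omega(v,\bar v)$ on the generalized eigenspace of $e^{2\pi i\theta}$. The eigenvalue and its conjugate are {\it definite} if this form is definite. Simple eigenvalues are definite. For a product of planar rotations, $s_A(\theta)$ is the number of factors of angle $2\pi\theta$ minus the number of factors of angle $-2\pi\theta$.

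\begin{theo}[Naishul's Theorem for symplectic maps]\label{main}
Let $f$ and $g$ be symplectic germs of $\R^{2d}$ conjugated by a symplectic homeomorphism. Put $A=Df(0)$ and $B=Dg(0)$.
\begin{itemize}
\item[i)] If $1$ is an eigenvalue of neither $A$ nor $B$, then their hyperbolic parts are conjugated by a linear symplectic map.
\item[ii)] If no eigenvalue of $A$ or $B$ is a root of unity, then $s_A=s_B$.
\item[iii)] If, in addition to the hypothesis of ii), the eigenvalues of $A$ on the unit circle are simple, or just definite, then $A$ and $B$ are conjugate in $Sp(2d,\R)$.
\end{itemize}
\end{theo}

Point iii) follows from the other two. By i), $A$ and $B$ have the same number of eigenvalues on the unit circle, counted with multiplicity. For $A$ this number is $2\sum|s_A(\theta)|$. By ii), the eigenvalues of $B$ on the circle are then those of $A$, and they are definite with the same signs. A definite eigenvalue corresponds to a product of equal planar rotations, and iii) follows.

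In particular, the derivatives are conjugate whenever both points are hyperbolic. This has a global consequence.

\begin{coro}
Let $f,g$ be smooth symplectic Anosov diffeomorphisms of closed manifolds, conjugated by a symplectic homeomorphism $h$. Then their derivatives along corresponding periodic orbits are conjugate, and corresponding ergodic measures have the same Lyapunov exponents. If $g$ is an irreducible toral automorphism with no three eigenvalues of the same modulus, and $f$ is $C^1$ close to $g$, then $f$ and $g$ are $C^1$ conjugate.
\end{coro}
\pf The first claim is Theorem \ref{main} applied to the iterates. By \cite[Theorem 1.4]{Kal}, the exponents of a H\"older linear cocycle over $f$ for an ergodic measure are limits of its exponents at periodic orbits. A conjugacy of Anosov maps is H\"older, so this applies to $Df\oplus e^c\,Dg\circ h$. Taking $c$ large enough to separate the exponents of the two summands gives the second claim. Finally, \cite[Theorem 1.1]{GKS} says that a $C^1$ small perturbation of such an automorphism with conjugate periodic data is $C^1$ conjugate to it.\fin

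The proof of Theorem \ref{main} is organized as follows. In Section 3 we turn the local conjugacy into a uniformly small perturbation of a global map, and we deduce ii) from a theorem of Conley and Zehnder. In Section 4 we show that a stable critical value of the action for $f$ produces an almost periodic orbit of $g$ with nearly the same action. In Section 5 we apply this to chains which follow $f$ for $n+1$ steps and come back in $n$ steps. Their actions are exponentially small, and their asymptotics give i).

\section{Commutators and the rotation numbers}
The maps $g_k=h_k^{-1}\circ g\circ h_k$ are symplectic embeddings of a fixed ball $\{|x|\le3r_0\}$. They fix $0$ and converge uniformly to $f$. We work in products $P=V^M$, whose factors we call {\it slots}. The norm on $P$ is the largest of the Euclidean norms of the slots, and $\B_r$ is the open ball of radius $r$ around $0$. The maps $h$ and $h_k$ act on $P$ slot by slot.

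\begin{lema}\label{ext}
Let $\psi$ be a symplectic germ of $P$, let $L=D\psi(0)$ and let $\eps_0>0$. There is a compactly supported Hamiltonian isotopy $\chi^t$, with $\chi^t(0)=0$ and $D\chi^t(0)=I$, such that $\hat\psi=L\circ\chi^1$ equals $\psi$ near $0$ and $\|D\hat\psi-L\|\le\eps_0$ everywhere. If $1$ is not an eigenvalue of $L$ and $\eps_0$ is small, then
\begin{equation}\label{coer}
|x|\le C\,|\hat\psi(x)-x|\qquad\text{for all }x.
\end{equation}
\end{lema}
\pf The generating function of $L^{-1}\psi$ vanishes to third order at $0$. Cutting it off in a small ball gives a $C^2$ small function $S$, and we let $tS$ generate $\chi^t$. For (\ref{coer}), note that $|\hat\psi(x)-Lx|\le\eps_0|x|$.\fin

This extension uses derivatives, so it cannot be applied to the $g_k$ uniformly in $k$. However, the product of a map with its inverse is a commutator, and a commutator can be cut off continuously. This device comes from Buhovsky, Humili\`ere and Seyfaddini \cite{BHS2}. We write $\tilde L$ for a lift of a linear symplectic map $L$ to the universal cover of the symplectic group.

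\begin{lema}\label{comm}
There is $r>0$ such that, for every $M$ and all slots $i\ne j$, the following holds. For $\psi=f$, and for $\psi=g_k$ with $k$ large, there is a Hamiltonian isotopy $\Theta^t_{ij}(\psi)$ of $P$, supported in a compact set independent of $k$, such that:
\begin{itemize}
\item[i)] On $\B_r$, the map $\Theta^1_{ij}(\psi)$ applies $\psi$ to slot $i$, applies $\psi^{-1}$ to slot $j$, and fixes the other slots.
\item[ii)] $\Theta^1_{ij}(g_k)\to\Theta^1_{ij}(f)$ uniformly on $P$.
\item[iii)] The isotopy fixes $0$. Its derivative there represents $\tilde L$ in slot $i$ times $\tilde L^{-1}$ in slot $j$, for any lift of $L=D\psi(0)$.
\end{itemize}
\end{lema}
\pf Identify $V$ with $\C^d$. Consider the unitary flow which fixes $x_i+x_j$ and the other slots, and rotates $x_i-x_j$ by the angle $\pi t$. Multiply its Hamiltonian by cut-off functions of the first integrals $|x_i|^2+|x_j|^2$ and $|x_l|^2$, $l\neq i,j$. We get a flow $\varsigma^t$, supported in $\B_{2r_0}$ and linear on $\B_{r_0}$, such that $\varsigma^1$ exchanges the two slots on $\B_{r_0}$. Let $\psi_i$ be $\psi$ acting on slot $i$ only, and put
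\[
\Theta^t_{ij}(\psi)=(\psi_i\circ\varsigma^t\circ\psi_i^{-1})\circ\varsigma^{-t}.
\]
The first factor is extended by the identity outside $\psi_i(\B_{2r_0})$. Point i) is a direct computation, and ii) follows from the convergence of $g_k^{\pm1}$ to $f^{\pm1}$. The derivative at $0$ represents $\tilde L_i\,\tilde\varsigma\,\tilde L_i^{-1}\tilde\varsigma^{-1}$. Conjugation by $\tilde\varsigma$ moves a path from slot $i$ to slot $j$, which gives iii).\fin

Let $\mu$ be the Conley--Zehnder index of a linear symplectic path whose endpoint does not have the eigenvalue $1$. It is defined on the universal cover, invariant under conjugacy and additive under direct sums. We normalize it so that rotation through the total angle $2\pi\theta$ has index $2\lfloor\theta\rfloor+1$. If no eigenvalue of $A$ is a root of unity, Bott's iteration formula \cite[Chapter 9]{Lon} reads
\begin{equation}\label{bott}
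\mu(\tilde A^n)=n\,\bar\mu(\tilde A)+\sum_{0<\theta<1/2}s_A(\theta)\,\big(1-2\{n\theta\}\big).
\end{equation}
Here $\bar\mu(\tilde A)\in\R$ is the mean index and $\{\cdot\}$ is the fractional part. We also use the following part of the Morse theory of asymptotically linear systems.

\begin{theo}[Conley--Zehnder \cite{CZ}]\label{cz}
Let $\phi^t$, $0\le t\le1$, be a Hamiltonian isotopy of $\R^{2D}$, $D\ge2$, which agrees outside a compact set with a linear isotopy $L^t$ such that $\det(L^1-I)\ne0$. If $\phi^1$ has exactly one fixed point $x$, and $\det(D\phi^1(x)-I)\neq0$, then $\mu(D\phi^t(x))=\mu(L^t)$.
\end{theo}

\begin{prop}\label{index}
If $1$ is an eigenvalue of neither $A^n$ nor $B^n$, then
\[
\mu(\tilde A^n)-n\mu(\tilde A)=\mu(\tilde B^n)-n\mu(\tilde B).
\]
\end{prop}
\pf On $P=V\times V^n$ put $\Theta^t(\psi)=\Theta^t_{01}(\psi)\circ\dots\circ\Theta^t_{0n}(\psi)$. On a neighbourhood of $0$ independent of $k$, its time one map is
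\[
U(\psi)=\psi^n\times\psi^{-1}\times\dots\times\psi^{-1}.
\]
Let $\hat U=L\circ\chi^1$ be an extension of $U(f)$ given by Lemma \ref{ext} and satisfying (\ref{coer}). Let the path $L^t$ represent $\tilde A^n\times\tilde A^{-1}\times\dots\times\tilde A^{-1}$, and put
\[
\phi_k^t=L^t\circ\chi^t\circ\Theta^t(f)^{-1}\circ\Theta^t(g_k).
\]
On a small neighbourhood of $0$ independent of $k$ we have $\phi_k^1=h_k^{-1}\circ U(g)\circ h_k$. So $0$ is the only fixed point there, and it is non-degenerate. Since $\phi_k^1\to\hat U$ uniformly, (\ref{coer}) shows that there is no other fixed point for large $k$. By Lemma \ref{comm} iii), the path $D\phi_k^t(0)$ represents a conjugate of $\tilde B^n\times\tilde B^{-1}\times\dots\times\tilde B^{-1}$. Theorem \ref{cz} gives the identity.\fin

It remains to read the signatures from the indices (compare \cite{GiGu}).

\medskip\noindent{\it Proof of Theorem \ref{main} ii). }
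Put $s=s_A-s_B$ and $b(x)=1-2\{x\}$. By (\ref{bott}) and Proposition \ref{index}, the sum $\sum_\theta s(\theta)b(n\theta)$ is a constant times $n$. It is bounded, so it vanishes for all $n\ge1$. The support of $s$ is a finite set of irrational numbers. Suppose it is not empty. The relation ``$\theta'\equiv j\theta$ mod $1$ for some integer $|j|\ge2$'' has no cycle among irrational numbers. So some $\theta_0$ in the support is not such a multiple of any element of the support.

The Fourier series of $b$ is $\sum_{j\ne0}e^{2\pi ijx}/(\pi ij)$. By equidistribution, the mean value over $n$ of $b(n\theta)e^{-2\pi in\theta_0}$ is $1/(\pi ij)$ if $\theta_0\equiv j\theta$, and is $0$ if there is no such $j$. The case $j=-1$ does not occur in $(0,1/2)$. Taking mean values we get $s(\theta_0)=0$, a contradiction.\fin

\section{Saddles of the action}
\subsection{Saddles}
A smooth function $S$ on a Euclidean space $E$ is {\it tame} if $\nabla(S-Q)$ is bounded for some non-degenerate quadratic form $Q$. Its gradient flow is then complete, and $|\nabla S|\to\infty$ at infinity.

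Let $D^\pm$ be closed cells whose dimensions add up to $\dim E$. Two continuous maps $C^\pm:D^\pm\to E$ are {\it linked} if $(x,x')\mapsto C^-(x)-C^+(x')$ has no zero on $\partial(D^-\times D^+)$ and has non-zero degree at $0$. We say that a function $S$ has a {\it saddle of level $c$, depth $\kappa$ and error $\eps$} if there are linked maps such that
\[
\begin{array}{ll}
S\circ C^-\le c+\eps\ \text{ on }D^-,\qquad&S\circ C^-\le c-\kappa+\eps\ \text{ on }\partial D^-,\\[2pt]
S\circ C^+\ge c-\eps\ \text{ on }D^+,&S\circ C^+\ge c+\kappa-\eps\ \text{ on }\partial D^+.
\end{array}
\]
A saddle persists when we add a non-degenerate quadratic form in new variables: multiply $D^\pm$ by large balls in its positive and negative spaces.

\begin{lema}\label{saddle}
\noindent
\begin{itemize}
\item[i)] A tame function with a saddle as above, where $2\eps<\kappa$, has a critical value in $[c-\eps,c+\eps]$.
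\item[ii)] Let $S_t$, $0\le t\le1$, be a smooth path such that $\nabla(S_t-Q)$ is uniformly bounded, with $Q$ non-degenerate, and $|\partial_tS_t(x)|\le C(1+|x|)$. Suppose that $|\partial_tS_t|<\eps'$ at every critical point of $S_t$. Then a saddle of $S_0$ gives a saddle of $S_1$ with the same level and depth, and with error increased by $\eps'$.
\item[iii)] Let $S$ be smooth on $Z\times Y$, and let $\bar S$ be a continuous function on a compact set $D\subset Z$ which has a saddle contained in $D$. Suppose that $\nabla_y(S-Q(y))$ is bounded on $D\times Y$, with $Q$ non-degenerate on $Y$. Suppose also that, for $z\in D$, every critical value of $S(z,\cdot)$ differs from $\bar S(z)$ by less than $\eps'$. Then $S$ has a saddle with the same level and depth, and with error increased by $\eps'$.
\end{itemize}
\end{lema}
\pf i) Move $C^-$ by the downward gradient flow. Since $2\eps<\kappa$, neither cell ever meets the boundary of the other, so they remain linked. If there were no critical value in $[c-\eps,c+\eps]$, the cell $C^-$ would eventually lie in $\{S<c-\eps\}$ and miss $C^+$.

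ii) The set of pairs $(t,x)$ with $\nabla S_t(x)=0$ is compact. Take a smooth function $0\le\chi\le1$ which vanishes near this set, and equals $1$ outside a compact set on which $|\partial_tS_t|<\eps'$. The vector field $-\chi\,\partial_tS_t\,\nabla S_t/|\nabla S_t|^2$ is bounded. Along its trajectories, $S_t$ has derivative $(1-\chi)\partial_tS_t$. We move both cells by this isotopy.

iii) Let $Y^\pm$ be the positive and negative spaces of $Q$. There is $K>0$ such that $\pm(S-\bar S)\ge-K$ on $D\times Y^\pm$. Choose balls $B^\pm\subset Y^\pm$ so large that $\pm(S-\bar S)>K+\kappa$ on $D\times\partial B^\pm$. Let $\Upsilon_z^t$ be the gradient flow of $S(z,\cdot)$, and let $C^\pm$ be the cells of $\bar S$. Define
\[
C_t^\pm(x,y)=\big(C^\pm(x),\ \Upsilon^{\pm t}_{C^\pm(x)}(y)\big),\qquad(x,y)\in D^\pm\times B^\pm .
\]
These maps are linked for $t=0$. For $t\ge0$ they can meet only over a common point of $C^-$ and $C^+$, and by the choice of $B^\pm$ only for interior values of $y$. So they remain linked. For large $t$, the hypothesis on the critical values and the compactness of $D$ give $\pm(S-\bar S)\ge-\eps'$ on the image of $C_t^\pm$. This is the required saddle.\fin

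Taking $Z=\{0\}$ in iii), we see that a tame function whose only critical value is $0$ has saddles of level $0$ with any depth and any positive error.

\subsection{Generating functions}
For a symplectic diffeomorphism $\psi$ of $P$, let $\sigma_\psi$ be a primitive of $\psi^*\lambda-\lambda$. We take it compactly supported when $\psi$ is. For the other maps below we require $\sigma_\psi(0)=0$. To a point $X=(q,p)$ with image $X'=(q',p')=\psi(X)$ we attach the {\it mixed point} $w=(q,p')$.

A function $T(w,\eta)$ {\it generates} $\psi$ if the solutions of $\partial_\eta T=0$ correspond bijectively to the points $X$, in such a way that $w$ is the mixed point and
\begin{equation}\label{gen}
\nabla_wT=(p-p',\,q'-q),\qquad T=\sigma_\psi(X)+\tfrac12\omega(X',X)+\tfrac12(q'-q)\cdot(p'-p).
\end{equation}
The second formula follows from the first up to a constant, and it fixes that constant. If $X\mapsto w$ is a diffeomorphism, no variable $\eta$ is needed.

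We use the following classical fact \cite{Cha,Vit}. Let $\psi^t$ be the isotopy of a compactly supported Hamiltonian $H_t$, with $\dot q=\partial_pH_t$ and $\dot p=-\partial_qH_t$. Then $\psi^t$ is generated by a smooth path $T_t$, where $T_0=Q(\eta)$ is a non-degenerate quadratic form and $T_t-Q$ has bounded first derivatives in $(t,w,\eta)$. Moreover,
\begin{equation}\label{hj}
\partial_tT_t=H_t(X')\qquad\text{where }\partial_\eta T_t=0 .
\end{equation}

From now on, $1$ is an eigenvalue of neither $A$ nor $B$. We choose linear symplectic coordinates for $f$ as follows. The hyperbolic and neutral subspaces of $A$ are coordinate factors. The stable space lies in $\{p=0\}$ and the unstable space lies in $\{q=0\}$. Finally, $\{p=0\}$ is transverse to $A^{\pm1}\{q=0\}$, which holds after a generic choice of Lagrangian in the neutral factor. We choose coordinates for $g$ in the same way. These changes do not affect the hypotheses.

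Let $F,G$ be extensions of $f,g$ given by Lemma \ref{ext}, with $\eps_0$ small. By the transversality condition, $F^{\pm1}$ and $G^{\pm1}$ have generating functions without auxiliary variables. These differ from quadratic forms by functions with bounded gradient.

Let $M$ be even and let $\pi$ be a permutation of the slots. Choose $F_j=F$ for half of the slots and $F_j=F^{-1}$ for the other half. Define $\cF:P\to P$ by $\cF(x)_{\pi(j)}=F_j(x_j)$, and define $\cG$ in the same way. We assume that, along each cycle of $\pi$, the maps $F_j$ compose to $F$ or $F^{-1}$. Then $0$ is the only fixed point of $\cF$, and it is non-degenerate. So the generating function $\cS_F(w)$ of $\cF$ is tame and its only critical value is $0$. The same holds for the generating function $\cS_G$ of $\cG$.

\subsection{Carrying a saddle through the conjugacy}
Let $\varpi$ be a modulus of continuity of $h^{-1}$ near $0$, with $\varpi(t)>0$ for $t>0$. With our norm it serves for all $M$.

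\begin{prop}\label{transfer}
There is $r_1>0$, independent of $M$ and $\pi$, with the following property. Let $H$ be a smooth $\Lambda$-Lipschitz function with compact support in $h(\B_{r_1})\setminus\{0\}$, and extend $H\circ h$ by zero. Let $\Phi$ be a smooth compactly supported function such that
\[
|\Phi(x)-H\circ h(x')|<\eps\qquad\text{whenever }|x-x'|\le2\varpi(\Lambda).
\]
Suppose that $\cS_F+\Phi$ has a saddle of level $c$, error $\eps$ and depth greater than $6\eps$. Then there is a point $w$, equal to $0$ or within distance $\Lambda$ of the support of $H$, such that
\[
|\nabla\cS_G(w)|\le\Lambda,\qquad|\cS_G(w)+H(w)-c|\le4\eps+2\Lambda^2 .
\]
\end{prop}
\pf In this proof $k\to\infty$ and everything else is fixed. Pair each slot $i$ carrying $F$ with a slot $j$ carrying $F^{-1}$, and let $\Theta^t(\psi)$ be the composition of the $\Theta_{ij}^t(\psi)$ over the pairs. Put $\Psi_k^t=\Theta^t(f)^{-1}\circ\Theta^t(g_k)$ and $\Psi_k=\Psi_k^1$. Then $\Psi_k\to\mathrm{id}$ uniformly. Since the pairs are disjoint, there is $r_1$, independent of $M$, such that for large $k$
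\begin{equation}\label{loc}
\cF\circ\Psi_k=h_k^{-1}\circ\cG\circ h_k\qquad\text{on }\B_{2r_1}.
\end{equation}
As in Proposition \ref{index}, the origin is then the only fixed point of $\cF\circ\Psi_k$.

Let $\phi^t$ be the flow of $H$. Then $H_k=H\circ h_k$ is supported in $\B_{r_1}$ and converges uniformly to $H\circ h$. Its flow $\phi_k^t=h_k^{-1}\circ\phi^t\circ h_k$ moves points by at most $\varpi(\Lambda)+o(1)$ for $0\le t\le1$.

Let $T_t$ generate $\Psi_k^t$ and let $T_t'$ generate $\phi_k^t$. Take three points $X^i=(q^i,p^i)\in P$, $i\in\Z/3\Z$, and write $x=(q^2,p^0)$, $v=(q^1,p^2)$, $v'=(q^0,p^1)$. We consider functions of the form
\[
K(x)+T(v,\eta)+T'(v',\eta')+\sum_iq^i\cdot(p^{i+1}-p^i).
\]
The last sum is a non-degenerate quadratic form in $(v-x,v'-x)$. We start with $K=\cS_F+\Phi$, $T=T_0$ and $T'=T_0'$. This function has the given saddle. We deform it in three steps, and apply Lemma \ref{saddle} ii) to each of them.

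{\it First step.} Fix a point $v_\infty$ whose $q$ coordinate is not that of any point in the supports of the isotopies $\Psi_k^t$. Take $T=T_t(v_\infty,\eta)$. By (\ref{hj}), the $t$-derivative vanishes at critical points.

{\it Second step.} Take $T=T_1(v_\infty+t(v-v_\infty),\eta)$; this follows Viterbo's argument for $C^0$ continuity \cite{Vit}. At a critical point, (\ref{gen}) shows that the gradient of $T_1$ in its first variable has the size of a displacement of $\Psi_k$. So it is $o(1)$. The remaining equations then show that $v-x$ and $\nabla K(x)$ are $o(1)$. Hence $v$ is bounded independently of $k$, and the $t$-derivative at critical points is $o(1)$.

{\it Third step.} Keep $T=T_1$, and take $K=\cS_F+(1-t)\Phi$ and $T'=T_t'$. At a critical point, the equations in the variables $v,\eta,v',\eta'$ say that $X^1=\phi_k^t(X^0)$ and $X^2=\Psi_k(X^1)$. Hence $|x-X^1|\le2\varpi(\Lambda)$ for large $k$. By (\ref{hj}), the $t$-derivative is $H_k(X^1)-\Phi(x)$, which is smaller than $\eps$ in absolute value.

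The final function has a saddle of error $3\eps$, so it has a critical value within $3\eps$ of $c$. At the critical point we also have $X^0=\cF(X^2)$. By (\ref{gen}), the value is
\[
\sigma_\cF(X^2)+\sigma_{\Psi_k}(X^1)+\sigma_{\phi_k^1}(X^0).
\]
This is the value, at the fixed point $X^0$, of a primitive of $(\cF\circ\Psi_k\circ\phi^1_k)^*\lambda-\lambda$. At the origin this primitive equals $c_k=\sigma_{\Psi_k}(0)$. We have $c_k\to0$. Indeed, the first two steps with $\Phi=0$ turn a saddle of $\cS_F$ of level $0$ and arbitrarily small error into a saddle of a function whose only critical value is $c_k$.

The point $X^0$ is the origin or lies in the support of $H_k$. By (\ref{loc}), $Y=h_k(X^0)$ is a fixed point of $\cG\circ\phi^1$. Put $Y'=\phi^1(Y)$. The form $h_k^*\lambda-\lambda$ is exact on the ball where $h_k$ is defined, so conjugation by $h_k$ preserves the differences between values of primitives at fixed points. Our critical value is therefore
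\[
c_k+\sigma_\cG(Y')+\sigma_{\phi^1}(Y)=c_k+\sigma_\cG(Y')+H(Y)+\int_{\{\phi^t(Y)\}}\lambda .
\]
The integral differs from $\frac12\omega(Y,Y')$ by at most $\Lambda^2/2$. Let $w$ be the mixed point of $Y'\mapsto\cG(Y')=Y$. Then $|w-Y|\le\Lambda$ and $|\nabla\cS_G(w)|=|Y-Y'|\le\Lambda$. By (\ref{gen}), $\cS_G(w)$ differs from $\sigma_\cG(Y')+\frac12\omega(Y,Y')$ by at most $\Lambda^2/2$. Finally $|H(w)-H(Y)|\le\Lambda^2$, and we take $k$ so large that $|c_k|\le\eps$.\fin

\section{The action of closed chains}
Fix $\rho\in(0,1)$ which is the modulus of an eigenvalue of $A$ or $B$. Choose $0<\gamma<1/100$ so that no other such modulus lies in $[\rho^{1+10\gamma},\rho^{1-10\gamma}]$, and put
\[
\nu=\rho^{1-\gamma},\qquad\nu_1=\rho^{1-2\gamma},\qquad\nu_2=\rho^{1+\gamma}.
\]
We state the definitions and estimates for $F$. They apply equally to $G$.

Write $V=E^s\oplus E^c\oplus E^u$, where $E^s$ collects the eigenvalues of $A$ of modulus at most $\rho$, $E^u$ those of modulus at least $1/\rho$, and $E^c$ all the others. Let $E_\rho\subset E^s$ and $E_{1/\rho}\subset E^u$ correspond to the moduli $\rho$ and $1/\rho$ exactly. Any of these spaces may be zero. The spectral projections are denoted by $\Pi$ with the same indices. The form $\omega$ pairs $E^s$ with $E^u$, $E_\rho$ with $E_{1/\rho}$, and $E^c$ with itself.

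We take $\eps_0$ so small that two standard facts hold. First, let $t$ be one of $\nu^{\pm1},\nu_1^{\pm1},\nu_2^{\pm1}$. If $v_{j+1}=A_jv_j+e_j$ for $0\le j<l$, with $\|A_j-A\|\le\eps_0$, then
\begin{equation}\label{dich}
|v_j|\le Ct^j\Big(|\Pi_{<t}v_0|+t^{-l}|\Pi_{>t}v_l|+\max_it^{-i}|e_i|\Big).
\end{equation}
Here $\Pi_{<t}$ and $\Pi_{>t}$ are the projections for moduli less than and greater than $t$, and $C$ does not depend on $l$. For $A_j=A$ this is variation of constants, forwards for $\Pi_{<t}$ and backwards for $\Pi_{>t}$. The terms $(A_j-A)v_j$ are then absorbed in $\max_jt^{-j}|v_j|$.

Second, the strong stable manifold $W^s=\{s:\ F^js=O(\nu^j)\}$ is a smooth graph over $E^s$, tangent to $E^s$ at $0$ (see \cite[Section 6.2]{KH}). On bounded sets, each derivative of $F^j|_{W^s}$ is $O(\nu^j)$. The same holds for $F^{-1}$, with a graph $W^u$ over $E^u$.

Since $F(x)-Ax=O(|x|^2)$ and $\nu^2<\rho^{1+10\gamma}$, the limits
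\[
\xi(s)=\lim_{j\to\infty}A^{-j}\Pi_\rho F^js,\qquad\zeta(u)=\lim_{j\to\infty}A^j\Pi_{1/\rho}F^{-j}u
\]
exist and are smooth on $W^s$ and $W^u$. Their derivatives at $0$ are $\Pi_\rho$ and $\Pi_{1/\rho}$, and variation of constants gives
\begin{equation}\label{asy}
\Pi^sF^js=A^j\xi(s)+O(\nu_2^j),\qquad\Pi^uF^{-j}u=A^{-j}\zeta(u)+O(\nu_2^j).
\end{equation}

\subsection{Going forth and coming back}
Take $M=2n+2$. The permutation $\pi$ is the cycle $i\mapsto i+1$ on $\Z/(2n+1)\Z$, together with one spare slot which it fixes. The slots $0,\dots,n$ carry $F$ and the others carry $F^{-1}$. Each $w\in P$ is the mixed point of a unique pair $X\mapsto\cF(X)$. On the cycle we read this pair as a {\it closed chain}, made of the steps
\[
x_j\mapsto Fx_j\quad(j=0,\dots,n),\qquad Fy_j\mapsto y_j\quad(j=n-1,\dots,0).
\]
We put $x_{n+1}=Fx_n$ and $y_n=Fy_{n-1}$. The {\it jumps} $e_i=\cF(X)_i-X_i$ are the vectors $Fx_j-x_{j+1}$ and $y_{j+1}-Fy_j$, the jump in the spare slot, and the two turning jumps
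\[
e_0=y_0-x_0,\qquad e_{n+1}=x_{n+1}-y_n.
\]
By (\ref{gen}), $d\cS_F=\sum_i\omega(e_i,dw_i)$. Consider the linear map
\[
z(w)=(\Pi^sw_0,\ \Pi^uw_{n+1})\in E^s\times E^u .
\]
By our choice of coordinates, $z(w)=(\Pi^sx_0,\Pi^ux_{n+1})$. The derivative of $\cS_F$ along the fibres of $z$ controls all components of the jumps except $\Pi^ue_0$ and $\Pi^se_{n+1}$. We call $w$ {\it admissible} if, after discarding these two components, every jump has norm at most $\nu^n$.

For $(s,u)\in W^s\times W^u$, let $X_n(s,u)\in P$ have $0$ in the spare slot and
\[
F^{\,\mathrm{dist}(i,0)}s+F^{-\mathrm{dist}(i,n+1)}u
\]
in slot $i$, where distances are measured along the cycle. Put
\[
\beta_n(s,u)=\omega\big((A-I)A^n\xi(s),\ \zeta(u)\big).
\]
The next lemma treats a boundary value problem of Shilnikov's type \cite{Shi}. The idea of reading multipliers from exponentially small terms of the action is familiar from work on the length spectrum \cite{HKS}.

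\begin{lema}\label{chain}
Let $w$ be admissible, with $z(w)$ in a fixed bounded set, and let $(s,u)\in W^s\times W^u$ be the point lying over $z(w)$. The following hold uniformly as $n\to\infty$.
\begin{itemize}
\item[i)] $|w-X_n(s,u)|\to0$.
\item[ii)] $\cS_F(w)=\beta_n(s,u)+o(\rho^n)$.
\item[iii)] Let $\tau=n^a\rho^n$, with $a\ge0$ fixed. If all the jumps are $O(\tau)$, then $A^n\xi(s)$ and $A^{-n}\zeta(u)$ are $O(\tau)$.
\end{itemize}
\end{lema}
\pf Put $m=\lfloor n/2\rfloor$. For $0\le j\le n$ put $\Delta_j=x_j-y_j$ and $\Delta'_j=x_{j+1}-y_j$. Each of the sequences $x,y,\Delta,\Delta'$ satisfies a recurrence $v_{j+1}=A_jv_j+O(\nu^n)$, where $A_j$ is an average of $DF$ over a segment.

{\it Size of the chain.} Let $K=1+\max_j(|x_j|,|y_j|)$. Using (\ref{dich}) with $t=\nu^{-1}$ and with $t=\nu$, we get
\begin{equation}\label{diff}
|\Delta_j|\le CK\nu^{n-j},\qquad|\Delta'_j|\le CK\nu^j .
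\end{equation}
Since $\Delta_j'-\Delta_j=Fx_j-x_j+O(\nu^n)$, inequality (\ref{coer}) gives
\begin{equation}\label{size}
|x_j|+|y_j|\le CK(\nu^j+\nu^{n-j}).
\end{equation}
Now apply (\ref{dich}) to $x$ and $y$, with $t=\nu_1$ before time $m$ and with $t=\nu_1^{-1}$ after time $m$. At the outer ends the data are given by $z(w)$, up to $O(\nu^n)$. At time $m$ we use (\ref{size}). We obtain $K\le C+C\rho^{\gamma m}K$, so $K$ is bounded for large $n$. By (\ref{diff}), all the jumps are now $O(\nu^n)$. By (\ref{coer}), so is the content of the spare slot.

{\it The middle of the chain.} For $j\le m$ put $v_j=x_j-F^js$. Then $\Pi^sv_0=0$ and $v_m=O(\nu^m)$. So (\ref{dich}) gives $|v_j|\le C\nu_1^j\rho^{\gamma m}$. The same argument applies to $y$, and backwards from the other end. This proves i).

By (\ref{size}), $\|A_j-A\|\le C\nu^j$ for $j\le m$. Put $\vartheta=\rho^{(1+\gamma/2)m}$. Since $\|A^l\Pi^s\|\le C(1+l)^d\rho^l$ and $\nu\nu_1<\rho$, we have
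\[
\Pi^sv_m=\sum_{j<m}A^{m-1-j}\Pi^s\big((A_j-A)v_j+O(\nu^n)\big)=O(\vartheta).
\]
Together with (\ref{asy}), this determines $\Pi^sx_m$ up to $O(\vartheta)$. In the same way we determine $\Pi^sy_m$, $\Pi^ux_m$ and $\Pi^uy_m$.

For the components in $E^c$, (\ref{diff}) gives $\Delta_0=O(\nu^n)$ and $\Delta_{j+1}=A\Delta_j+O(\nu^n)$ for $j<m$. Since $\|A^{\pm l}\Pi^c\|\le C\rho^{-(1-10\gamma)l}$, we get $\Pi^c\Delta_m=O(\rho^{(1+8\gamma)m})$. Going backwards from $n$, the same holds for $\Pi^c\Delta_m'$. Now $\Delta'_m-\Delta_m=(A-I)x_m+O(\nu^n)$, and $A-I$ is invertible. So $\Pi^cx_m$ and $\Pi^cy_m$ are $O(\vartheta)$. Writing $\xi=\xi(s)$ and $\zeta=\zeta(u)$, we have shown that
\begin{equation}\label{mid}
x_m=A^m\xi+A^{m-n-1}\zeta+O(\vartheta),\qquad y_m=A^m\xi+A^{m-n}\zeta+O(\vartheta).
\end{equation}

{\it The action.} We have $\sigma_{F^{-1}}\circ F=-\sigma_F$. So (\ref{gen}) gives, up to $O(n\nu^{2n})$,
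\begin{align*}
\cS_F(w)={}&\sum_{j=0}^n\sigma_F(x_j)-\sum_{j=0}^{n-1}\sigma_F(y_j)+\tfrac12\omega(y_0,x_0)+\tfrac12\omega(x_{n+1},y_n)\\
&+\tfrac12\sum_{j=0}^{n-1}\omega(Fx_j,x_{j+1})+\tfrac12\sum_{j=0}^{n-2}\omega(y_{j+1},Fy_j).
\end{align*}
Integrating $F^*\lambda-\lambda$ along a segment, and comparing the image arc with its chord, we find
\[
\tfrac12\omega(y,x)+\sigma_F(x)-\sigma_F(y)=\tfrac12\omega(Fy,Fx)+O(|x-y|^3).
\]
Also, if $x'-x$ and $y'-y$ are $O(\nu^n)$, then
\[
\omega(y',y)+\omega(y,x)+\omega(x,x')=\omega(y',x')+O\big(\nu^n(|x-y|+\nu^n)\big).
\]
We apply these two rules alternately to the pairs $(x_j,y_j)$, for $j=0,\dots,m-1$. The first half of the sum collapses to $\frac12\omega(y_m,x_m)$. We apply them backwards to the pairs $(x_{j+1},y_j)$, for $j=n-1,\dots,m$. The second half collapses to $\frac12\omega(x_{m+1},y_m)$. By (\ref{diff}), the errors add up to $O(\nu^{3m})$. The two terms left over, $\sigma_F(x_m)$ and $\frac12\omega(Fx_m,x_{m+1})$, are also $O(\nu^{3m})$. Therefore
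\[
\cS_F(w)=\tfrac12\omega\big(y_m,(I-A)x_m\big)+O(\nu^{3m}).
\]
Substitute (\ref{mid}). Each of the two cross terms equals $\frac12\beta_n(s,u)$, and the error is $O(n^d\rho^m\vartheta+\nu^{3m})=o(\rho^n)$. This proves ii).

{\it Small jumps.} Under the hypothesis of iii), inequality (\ref{dich}) with $t=\nu_2^{-1}$ gives $|\Delta_j|\le C\tau\nu_2^{-j}$. Since $\rho\nu/\nu_2<1$, we get
\[
A^{-m}\Pi_{1/\rho}\Delta_m=\Pi_{1/\rho}\Delta_0+\sum_{j<m}A^{-j-1}\Pi_{1/\rho}\big((A_j-A)\Delta_j+O(\tau)\big)=O(\tau).
\]
By (\ref{mid}), the left side is $(A^{-1}-I)A^{-n}\zeta+o(\rho^n)$. This bounds $A^{-n}\zeta$. The same argument for $\Delta'$, run backwards, bounds $A^n\xi$.\fin

The lemma also applies to the linear map $F=A$. It shows that, for large $n$, the critical points of the quadratic form $\cS_A$ restricted to $\ker z$ form a bounded set. So this restriction is non-degenerate. Since $\nabla(\cS_F-\cS_A)$ is bounded, we may use Lemma \ref{saddle} iii) for the fibres of $z$.

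\subsection{Recovering the hyperbolic part}
Write $A|_{E_\rho}=\rho Re^N$, where $R$ is semisimple with eigenvalues of modulus one, $N$ is nilpotent, and $RN=NR$. By the Jordan form, there is a representation of $SL(2,\R)$ on $E_\rho$ which commutes with $R$ and sends $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ to $e^{tN}$. The identity
\[
\begin{pmatrix}1&n\\0&1\end{pmatrix}=\begin{pmatrix}1&0\\1/n&1\end{pmatrix}\begin{pmatrix}0&1\\-1&0\end{pmatrix}\begin{pmatrix}1/n&0\\0&n\end{pmatrix}\begin{pmatrix}1&0\\1/n&1\end{pmatrix}
\]
becomes $e^{nN}=U_nJD_nU_n$, with $U_n\to I$. There is a splitting $E_\rho=\bigoplus_{b\in\Z}V_b$, invariant under $R$, such that $D_n$ is multiplication by $n^b$ on $V_b$. Over $\C$, a Jordan block of size $\ell$ contributes one dimension to each of the weights $b=\ell-1,\ell-3,\dots,1-\ell$.

Put
\[
\xi^{(n)}=U_n\xi(s)\in E_\rho,\qquad\zeta^{(n)}=\omega\big((A-I)U_nJ\,\cdot\,,\ \zeta(u)\big)\in E_\rho^* .
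\]
We allow $n=\infty$, with $U_\infty=I$. An index $b$ denotes the component in $V_b$ or $V_b^*$. Then
\begin{equation}\label{graded}
\beta_n=\rho^n\sum_bn^b\,\zeta_b^{(n)}\big(R^n\xi_b^{(n)}\big).
\end{equation}
Together with $(\Pi^s-\Pi_\rho)s$ and $(\Pi^u-\Pi_{1/\rho})u$, the functions $\xi^{(n)},\zeta^{(n)}$ form a chart on a fixed neighbourhood of the origin in $W^s\times W^u$. These charts converge as $n\to\infty$. For integers $a\ge0$ and $l$, define
\[
Z_a^F=\big\{(s,u):\ \xi_b^{(\infty)}=0,\ \zeta_b^{(\infty)}=0\text{ for all }b>a\big\},\qquad\Gamma^F_{a,l}(s,u)=\zeta_a^{(\infty)}\big(R^l\xi_a^{(\infty)}\big).
\]

\begin{prop}\label{pairing}
If $(s_0,u_0)\in Z_a^F$ is close enough to the origin, then $(hs_0,hu_0)\in Z_a^G$ and
\[
\Gamma^G_{a,l}(hs_0,hu_0)=\Gamma^F_{a,l}(s_0,u_0)\qquad\text{for all }l\in\Z.
\]
\end{prop}
\pf We may assume $(s_0,u_0)\neq(0,0)$. We take this point in the domain of the charts, and so small that $X_n=X_n(s_0,u_0)$ lies in $\B_{r_1/2}$ for all $n$. Fix $l$, and put $\Gamma=\Gamma^F_{a,l}(s_0,u_0)$ and $\tau=n^a\rho^n$. We let $n\to\infty$ along a sequence on which $R^n\to R^l$, both for $F$ and for $G$.

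Choose $\delta>0$ so small that $|\Gamma+\delta|\ge\delta$. Then choose $r>0$ small in terms of $\delta$, $r_1$ and $(s_0,u_0)$. We use the bump function
\[
\varphi_n(w)=\delta\max\big(0,\ 1-|w-X_n|/r\big).
\]
Let $\Phi$ be a mollification of $\tau\varphi_n$ which differs from it by at most $\delta\tau/100$. Its Lipschitz constant is at most $\delta\tau/r$.

{\it A saddle for $F$.} Identify $W^s\times W^u$ with $E^s\times E^u$ by projection, and put
\[
\bar S(s,u)=\beta_n(s,u)+\tau\varphi_n\big(X_n(s,u)\big).
\]
Since $\tau=o(\nu^n)$, the critical points of $\cS_F+\Phi$ on the fibres of $z$ are admissible. By Lemma \ref{chain} i) and ii), over a bounded set their values differ from $\bar S$ by less than $2\delta\tau/100$.

The terms with $b>a$ in $\beta_n/\tau$ make up a quadratic form in the corresponding coordinates of the $n$-th chart. Its eigenvalues are at least a constant times $n$ in absolute value. Let $z^+,z^-$ be the components in its positive and negative spaces, and let $z'$ denote all the other coordinates. Let $z_0'$ be the value of $z'$ at $(s_0,u_0)$ in the limit chart. Consider the cells
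\begin{align*}
D^-&=\{|z'-z_0'|\le C_0r,\ |z^-|\le n^{-1/4},\ z^+=0\},\\
D^+&=\{z'=z_0',\ z^-=0,\ |z^+|\le n^{-1/4}\}.
\end{align*}
They cross transversally at one point, so they are linked. On both cells, the terms with $b\le a$ in $\beta_n/\tau$ add up to $\Gamma+O(r)+o(1)$. The maps $X_n(\cdot,\cdot)$ are uniformly Lipschitz, so the bump is $\delta-o(1)$ on $D^+$. Slots $0$ and $n+1$ of $X_n(s,u)$ are $s+o(1)$ and $u+o(1)$. So, for a large constant $C_0$ independent of $r$, the bump vanishes where $|z'-z_0'|=C_0r$. On the faces $|z^\pm|=n^{-1/4}$, the quadratic form tends to $\pm\infty$.

Thus $\bar S$ has a saddle of level $(\Gamma+\delta)\tau$, depth $\delta\tau$ and error $\delta\tau/100$. By Lemma \ref{saddle} iii), $\cS_F+\Phi$ has a saddle of the same level and depth, with error $\eps=3\delta\tau/100$.

{\it A chain for $G$.} The functions $\varphi_n\circ h^{-1}$, extended by zero, have a modulus of continuity independent of $n$. Hence there is $L$, independent of $n$, such that the $L$-Lipschitz function
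\[
w\longmapsto\inf_{w'}\big(\varphi_n\circ h^{-1}(w')+L|w-w'|\big)
\]
is within $\delta/200$ of $\varphi_n\circ h^{-1}$. It lies between $0$ and $\varphi_n\circ h^{-1}$. Mollify it and multiply by $\tau$. We get a smooth $L\tau$-Lipschitz function $0\le H\le\delta\tau$, within $\delta\tau/100$ of $\tau\varphi_n\circ h^{-1}$ and supported in $h(\{|w-X_n|\le2r\})$.

Since $\varpi(L\tau)\to0$, Proposition \ref{transfer} applies for large $n$. It gives a point $w$ whose jumps for $G$ are at most $L\tau$, and such that
\[
|\cS_G(w)+H(w)-(\Gamma+\delta)\tau|<\delta\tau/2 .
\]
As $|\Gamma+\delta|\ge\delta$, this excludes $w=0$. So $w$ is within $L\tau$ of the support of $H$, and $|\cS_G(w)/\tau-\Gamma|\le2\delta$.

Now apply Lemma \ref{chain} to $G$ and $w$, and call $(s_n',u_n')$ the point lying over $z(w)$. Pass to a subsequence on which it converges to some $(s',u')$. By point i), $h^{-1}s'$ and $h^{-1}u'$ are within $2r$ of $s_0$ and $u_0$. By point iii) and the factorization of $e^{nN}$, the coordinates $\xi_b^{(n)}$ and $\zeta_b^{(n)}$ of $(s_n',u_n')$ are $O(n^{a-b})$. Therefore $(s',u')\in Z_a^G$, and every term with $b\ne a$ in (\ref{graded}) is $o(\tau)$. By point ii),
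\[
|\Gamma^G_{a,l}(s',u')-\Gamma|\le2\delta .
\]
The set $Z_a^G$ is closed and $\Gamma_{a,l}^G$ is continuous. We conclude by letting $\delta$ and $r$ tend to $0$.\fin

For large $a$, this says that $h$ carries the strong stable and strong unstable manifolds of $f$ into those of $g$. For the other values of $a$ it says that $h$ respects certain bilinear pairings. The ranks of these pairings give the next Proposition, which completes the proof of Theorem \ref{main}.

\begin{prop}
If $1$ is an eigenvalue of neither $A$ nor $B$, then $A$ and $B$ have the same Jordan blocks at every eigenvalue of modulus less than one. Consequently their hyperbolic parts are symplectically conjugate.
\end{prop}
\pf For $|\alpha|=1$, let $P_\alpha$ be the spectral projection of $R$ on $V_a\otimes\C$ for the eigenvalue $\alpha$, and let $m^F_a(\alpha)$ be its rank. Then
\[
\Gamma^F_{a,l}=\sum_\alpha\alpha^lK^F_\alpha,\qquad K^F_\alpha(s,u)=\zeta_a^{(\infty)}\big(P_\alpha\xi_a^{(\infty)}\big).
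\]
The sequences $l\mapsto\alpha^l$ are linearly independent. So Proposition \ref{pairing} gives $K_\alpha^F(s,u)=K_\alpha^G(hs,hu)$ near the origin of $Z_a^F$.

The set $Z_a^F$ is a product, on which $\xi_a^{(\infty)}$ and $\zeta_a^{(\infty)}$ range independently over neighbourhoods of $0$. Hence the functions $s\mapsto K^F_\alpha(s,u)$ span a complex vector space of dimension exactly $m_a^F(\alpha)$. The functions $s\mapsto K_\alpha^G(hs,hu)$ span a space of dimension at most $m_a^G(\alpha)$. Thus $m_a^F(\alpha)\le m_a^G(\alpha)$, and equality follows by exchanging $f$ and $g$.

The number of Jordan blocks of size $\ell$ with eigenvalue $\rho\alpha$ is $m_{\ell-1}(\alpha)-m_{\ell+1}(\alpha)$. So it is the same for $A$ and $B$. Since $\rho$ was arbitrary, the restrictions of $A$ and $B$ to their stable spaces are linearly conjugate. The form $\omega$ identifies the unstable space with the dual of the stable one, so this conjugacy extends to a symplectic conjugacy of the hyperbolic parts.\fin

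\end{document}
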